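\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\bM}{\mathbb M}
\newcommand{\bP}{\mathbb P}
\newcommand{\bE}{\mathbb E}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\CC}{\mathcal C}
\newcommand{\FF}{\mathcal F}
\newcommand{\HH}{\mathcal H}
\newcommand{\BB}{\mathcal B}
\newcommand{\EE}{\mathcal E}
\newcommand{\vep}{\varepsilon}
\newcommand{\tO}{\widetilde O}
\newcommand{\tphi}{\tilde\phi}
\newcommand{\sfc}{\mathsf c}
\newcommand{\sfe}{\mathsf e}
\newcommand{\sfk}{\mathsf k}
\newcommand{\sft}{\mathsf t}
\newcommand{\wick}[1]{{:}#1{:}}
\DeclareMathOperator{\Var}{Var}

\begin{document}
\title[Sharp rate for Brownian cover times]{The sharp rate in the limit law\\ for Brownian cover times of surfaces}
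\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\CC_\vep$ be the normalized $\vep$-cover time of a closed surface by Brownian motion, and let $L=\log(1/\vep)$. We prove that the distribution function of
$\sqrt{\CC_\vep}-2L+\frac12\log L+\sqrt{\pi/(2L)}$
is within $L^{-5/9+o(1)}$ of that of a Gumbel law shifted by the logarithm of a critical Liouville mass. Hence the limit law proved for the torus by Dembo, Rosen and Zeitouni holds on every closed surface, and its rate of convergence is exactly of order $L^{-1/2}$. We also obtain four terms in the expansion of the mean cover time.
\end{abstract}
\maketitle

\section{Introduction}
Let $\bM$ be a smooth, closed, connected Riemannian surface with area $|\bM|$ and distance $d$. Run Brownian motion, with generator $\frac12\Delta_\bM$, from any point $o$. Let $\widetilde\CC_\vep$ be the first time at which the closed $\vep$-neighborhood of its path is all of $\bM$, and put
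\[
\CC_\vep:=\frac{2\pi}{|\bM|}\widetilde\CC_\vep,\qquad L:=\log(1/\vep),\qquad m_\vep:=2L-\tfrac12\log L .
\]
For the unit flat torus, Dembo, Rosen and Zeitouni \cite[Theorem 1.1]{DRZ} prove that $\sqrt{\CC_\vep}-m_\vep$ converges to a randomly shifted Gumbel law. Their proof passes through several iterated limits and gives no rate. Here we find the exact rate, by computing the next term in the centering.

Let $h$ be the zero-average Gaussian free field (GFF) on $\bM$, whose covariance $G_\bM$ solves $-\Delta_\bM G_\bM(x,\cdot)=2\pi(\delta_x-|\bM|^{-1})$. Let $Z\in(0,\infty)$ be the total mass of its critical Liouville measure, normalized as in \eqref{Z}.

\begin{theorem}\label{main}
There is a universal constant $\kappa\in(0,\infty)$ such that, for every $\bM$ and every $\theta<5/9$,
\begin{equation}\label{eq:main}
\sup_{z\in\bR}\Big|\bP\Big(\sqrt{\CC_\vep}\le m_\vep-\sqrt{\frac{\pi}{2L}}+z\Big)-F_\star(z)\Big|=O(L^{-\theta}),
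\qquad F_\star(z):=\bE\,e^{-\kappa Ze^{-2z}} .
\end{equation}
\end{theorem}

The function $F_\star$ is the distribution function of $Y_\star=\frac12(W_\star+\log(\kappa Z))$, where $W_\star$ is a standard Gumbel variable independent of $Z$. Since $F_\star''$ is bounded, \eqref{eq:main} gives
\[
\bP(\sqrt{\CC_\vep}\le m_\vep+z)=F_\star(z)+\sqrt{\frac\pi{2L}}\,F_\star'(z)+O(L^{-\theta})
\]
uniformly in $z$. With the centering of \cite{DRZ}, the Kolmogorov distance to the limit is therefore asymptotic to $\sqrt{\pi/(2L)}\,\max F_\star'$. The expansion also holds for moments.

\begin{corollary}\label{moments}
For every integer $p\ge1$ and $\theta<5/9$, the $p$-th moment of $\sqrt{\CC_\vep}-m_\vep+\sqrt{\pi/(2L)}$ is $\bE Y_\star^p+O(L^{-\theta})$. In particular, with $\gamma_E$ denoting Euler's constant,
\begin{align*}
\frac{\pi}{|\bM|}\,\bE\widetilde\CC_\vep&=2L^2-L\log L+\big(\gamma_E+\bE\log(\kappa Z)\big)L-\sqrt{2\pi L}+O(L^{1-\theta}),\\
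\frac{\pi^2}{|\bM|^2}\Var\widetilde\CC_\vep&=\Big(\frac{\pi^2}6+\Var\log Z\Big)L^2+O(L^{2-\theta}).
\end{align*}
\end{corollary}

We do not compute $\kappa$, and we do not expect the exponent $5/9$ in the remainder to be optimal.

\subsection{Background and discussion}
The leading order of $\CC_\vep$ on a general surface was found in \cite{DPRZ}. The term $-\frac12\log L$ is due to Belius and Kistler \cite{BK} for the torus, and tightness on the sphere to Belius, Rosen and Zeitouni \cite{BRZ}. Limit laws were then proved for the binary tree \cite{CLS,DRZtree}, wired planar domains \cite{LS}, the discrete torus \cite{Zhou} and the continuous torus \cite{DRZ}. In \cite{LS,Zhou} the shift is identified through critical Liouville measure. We know of no earlier rate of convergence for a two-dimensional cover time.

The term $\sqrt{\pi/(2L)}$ is the counterpart of the correction predicted by Ebert and van Saarloos \cite{EvS} for Fisher--KPP fronts. That prediction was proved for a linear model with a moving boundary in \cite{Hen,BBHR}, and for the nonlinear equation in \cite{NRR}; see also \cite{Gra}. Their mechanism, a heat equation with a logarithmically moving wall, is the one at work here. The cover time satisfies no closed equation, so most of our work goes into deriving the heat equation and its boundary condition with enough precision.

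Several other ideas are borrowed. Barriers go back to Bramson \cite{Bra}. The decoupling in Lemma \ref{RK} is a variant of those in \cite{DPRZthick}, \cite{BRZ} and \cite[Appendix B]{DRZ}. Local times on circles are used as in \cite{Jego}. The isomorphism \eqref{iso} is a continuum form of \cite{EKMRS}; compare \cite{Szn}. Its use for limit laws of cover times, and the appearance of a zero-average field when real time is fixed, come from \cite{CLS,ABL,LS}.

Besides textbook material \cite{Jan,RY}, the proof uses the facts on critical chaos listed in Section \ref{sec:charts} and, only to show that $\kappa\ne0$, the theorem of \cite{BK}. It does not use the results of \cite{BRZ} or \cite{DRZ}.

\subsection{High level description of the proof}
We replace the motion by a Poisson process of paths, called a soup, and study the probability that a soup in the unit disc leaves a hole of radius $e^{-t}$ in a small central square. After normalization this is a function $H(t,y)$, where $(2t+y)^2$ is the intensity of the soup.

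\smallskip\noindent
$\bullet$ {\bf Step I.} When $y$ exceeds a power of $\log t$, two distant holes are very unlikely, so $H$ nearly solves the heat equation. This gives $H\approx\kappa t^{-3/2}ye^{-y^2/2t}$. All gaps and barrier heights are powers of $\log t$, which makes continuity and decoupling errors smaller than any power of $t$.

\smallskip\noindent
$\bullet$ {\bf Step II.} A Chen--Stein argument and the isomorphism theorem express covering probabilities, in the disc and on $\bM$, through $H$ and the GFF at an intermediate scale.

\smallskip\noindent
$\bullet$ {\bf Step III.} In the disc, Step II shows that $t^{3/2}H$ is nearly constant along a curve $y=y_*-\frac12\log t$. Solving the heat equation with this boundary condition multiplies the slope of $H$ by $1-\sqrt{2\pi/t}$.

\smallskip\noindent
$\bullet$ {\bf Step IV.} On $\bM$, Steps II and III show that the laws at comparable values of $L$ are within $L^{-5/9+o(1)}$ of each other. We sum over dyadic scales.

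\subsection{Structure of the paper}
Section \ref{sec:key} states three propositions and deduces Theorem \ref{main} from them. Section \ref{sec:prelim} contains the tools. The propositions are proved in Sections \ref{sec:first}--\ref{sec:second}, and Corollary \ref{moments} in Section \ref{sec:mom}.

\subsection{Notation}
Throughout, $L$ is large and $C,c$ are positive constants that depend at most on $\bM$. We write $X\lesssim X'$, or $X=\tO(X')$, if $|X|\le C(\log L)^CX'$. A quantity is \emph{negligible} if it is $O(L^{-p})$ for every $p$. We set
\[
\delta=\exp(-\log^{3/2}L),\qquad g=\lceil\log^2L\rceil,\qquad b=\log^3L,\qquad a=\log^4L .
\]
In statements whose large parameter is $t$, these conventions apply with $t$ in place of $L$. Under $\mathbf E_y$, $B$ is a standard linear Brownian motion started at $y$.

\section{Proof of Theorem \ref{main}: reduction to three propositions}\label{sec:key}

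\subsection{Charts and the critical mass}\label{sec:charts}
Split $\bM$ into finitely many \emph{pieces} $U$ with piecewise smooth boundaries. We require the closure of each piece to lie in a coordinate disc, in which the metric is $\lambda^2|dw|^2$ with $\frac12\le\lambda\le1$. For $x\in U$ put $w_x=w-w(x)$. The circle of \emph{level} $j$ around $x$ is $\{|w_x|=e^{-j}\}$, and $\rho_{x,j}$ is the uniform law on it. For any field $\psi$ we write $\psi_j(x)=\psi(\rho_{x,j})$. Set
\begin{equation}\label{Z}
M_n:=\sum_U\int_Ue^{2h_n-2n}d^2w,\qquad Z_n:=\sum_U\int_U\lambda^4(2n-h_n)e^{2h_n-2n}d^2w,\qquad Z:=\lim_{n\to\infty}Z_n .
\end{equation}

The following is known for a Dirichlet GFF $\phi$ in a disc. The measures $(2n-\phi_n)e^{2\phi_n-2n}d^2w$ converge weakly in probability to the critical Liouville measure \cite[Theorem 1.1]{Pow}. The measures $\sqrt n\,e^{2\phi_n-2n}d^2w$ converge to $\sqrt{2/\pi}$ times that measure \cite{HRV,JS}. The limit gives no mass to a fixed smooth curve, and its mass on a nonempty open set has all negative moments \cite{DRSV,JSW}; see the survey \cite{PowRev}.

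In a coordinate disc, $h$ is a Dirichlet GFF plus a smooth Gaussian field. Hence the limit in \eqref{Z} exists in probability and, using H\"older's inequality,
\begin{equation}\label{Zfacts}
\sqrt n\,M_n\ \text{is tight},\qquad \bE Z^{-p}<\infty\ \text{ for all }p>0 .
\end{equation}

\subsection{Holes in the disc}
In the \emph{disc soup}, independent planar Brownian paths arrive at rate $\frac12$ in a time parameter $u$. Each starts uniformly on the circle of radius $1/e$ and stops on the unit circle. Let $S_\gamma$ be the square of side $e^{-\gamma}$ centered at the origin. Define $q_\gamma(t,y)$ as the probability that, at time $u=(2t+y)_+^2$, some closed disc of radius $e^{-t}$ centered in $S_\gamma$ is unvisited. We call $\gamma$ \emph{$t$-admissible} if $\frac72\log^2t\le\gamma\le\frac92\log^2t$.

\begin{proposition}\label{first}
There is $\kappa\in[0,\infty)$ such that, uniformly in $y\in\bR$ and $t$-admissible $\gamma$,
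\[
te^{2\gamma+2y}q_\gamma(t,y)=\kappa y_+e^{-y^2/2t}+\tO(1).
\]
\end{proposition}

The next proposition treats two cases at once. It involves a number $\nu$ with $|\nu-\frac12\log L|\le1$.
\begin{itemize}
\item[(D)] The only piece is $S_{\gamma_0}$, where $\gamma_0$ is $L$-admissible, and $\lambda\equiv1$. The field $\psi$ is the Dirichlet GFF of the unit disc. For $|z|\le\log^6L$ we put $\mathsf p=1-q_{\gamma_0}(L,z-\nu)$ and $\omega=e^{-2\gamma_0-2z}$.
\item[(S)] The pieces are those of $\bM$, and $\psi=-h$. For $|z|\le2\log L$ we put $\mathsf p=\bP(\sqrt{\CC_\vep}\le2L+z-\nu)$ and $\omega=1+e^{-2z}$.
\end{itemize}
Take an integer $n\in[L^{1/3},L^{2/3}]$ and an $L$-admissible $\gamma$. The \emph{cells} are the closed squares of the coordinate grid of mesh $e^{-n-\gamma}$ that lie in the interior of a piece. Denote their centers by $x_i$, and set
\[
V_i:=z+2n+\psi_n(x_i)-2\log\lambda(x_i).
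\]

\begin{proposition}\label{compare}
Let $\sfc=\tO(1)$ and $\sfe\in[0,1]$. Suppose that for $|t-(L-n)|\le1$ the number $\gamma$ is $t$-admissible and
\begin{equation}\label{hyp}
e^{2\gamma+2v}q_\gamma(t,v-\nu)=\kappa v+\sfc+\tO\big(\sfe+v(n+v^2)/L\big),\qquad v\ge\log^6L .
\end{equation}
Then, in both cases,
\begin{equation}\label{eq:compare}
\mathsf p=\bE\exp\Big(-\sum_ie^{-2\gamma-2V_i}(\kappa V_i+\sfc)_+\Big)+\omega\,\tO\Big(\frac{\sfe}{\sqrt n}+\frac1{n^{3/2}}+\frac nL\Big).
\end{equation}
\end{proposition}

Case (D) lets us refine Proposition \ref{first}. Put $\nu(t):=\frac12\log t+\sqrt{\pi/(2t)}$.

\begin{proposition}\label{second}
There are numbers $\sfc_L=\tO(1)$ such that, for $t\in[L/2,2L]$, $t$-admissible $\gamma$ and $v\ge2\log^5L$,
\[
e^{2\gamma+2v}q_\gamma(t,v-\nu(t))=\kappa v+\sfc_L+\tO\big(L^{-1/3}+v^3/L\big).
\]
\end{proposition}

\subsection{Summing over scales, and the proof of Theorem \ref{main}}
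Call a point \emph{uncovered} if the closed ball of radius $\vep$ around it is unvisited. For $K\subset\bM$, let $\CC(K)$ be $2\pi/|\bM|$ times the first time at which $K$ has no uncovered point. Let $K^\vep$ be the $\vep$-neighborhood of $K$. We first note that
\begin{equation}\label{uppertail}
\bP\big(\CC(K)>(2L+y)^2\big)\le CL\,|K^\vep|\,e^{-2y},\qquad y\ge-2L .
\end{equation}
Indeed, along the motion $X$ the process $G_\bM(x,X_s)-\pi s/|\bM|$ is a local martingale. So the normalized hitting time $\tau$ of a ball of radius $\vep/2$ has mean at most $2L+C$ from every starting point. By Kac's moment bound, $\bE\exp\big(\frac{1-1/L}{2L+C}\tau\big)\le L$. Markov's inequality and a union bound over an $\vep/2$-net of $K$ give \eqref{uppertail}.

\begin{proof}[Proof of Theorem \ref{main}]
Write $F_L(z)=\bP(\sqrt{\CC_\vep}\le2L-\nu(L)+z)$. Take $n=\lceil L^{4/9}\rceil$, $\gamma=4\log^2L$ and $\sfc=\sfc_L$. Let $\Psi_L(z)$ be the expectation in \eqref{eq:compare} in case (S).

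If $L'\in[L,2L]$ and $|t-(L'-n)|\le1$, then $|\nu(t)-\nu(L')|\le Cn/L$. By Proposition \ref{second}, \eqref{hyp} therefore holds at $L'$, with $\nu=\nu(L')$ and $\sfe=L^{-1/3}$. Consequently
\begin{equation}\label{cauchy}
|F_{L'}(z)-\Psi_L(z)|\lesssim(1+e^{-2z})L^{-5/9},\qquad L\le L'\le2L,\quad |z|\le2\log L .
\end{equation}

Fix $z$. The increments of $h_n$ in a piece have variance at most $Ce^nd(x,x')$. By the Dudley and Borell inequalities and a union bound, with probability tending to one $h_n$ oscillates by at most $1/L$ on every cell, and $-a\le2n-h_n\le5n$ on all cells. The complement of the cells has area $O(e^{-n})$, so its contribution to $Z_n$ tends to zero in $L^1$. Thus the sum in \eqref{eq:compare} equals $e^{-2z}(\kappa Z_n+\tO(M_n))+o_\bP(1)$. By \eqref{Zfacts}, $\Psi_L(z)\to F_\star(z)$. Summing \eqref{cauchy} along $L,2L,4L,\dots$ gives
\begin{equation}\label{weighted}
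|F_L(z)-F_\star(z)|\lesssim(1+e^{-2z})L^{-5/9},\qquad|z|\le2\log L .
\end{equation}

On the unit torus, $(\sqrt{\CC_\vep}-m_\vep)/\log L\to0$ in probability \cite{BK}. If $\kappa$ were $0$, then \eqref{weighted} would give $F_L(-\frac15\log L)\to1$, a contradiction. So $\kappa>0$.

Finally, fix a small $\sigma>0$. By \eqref{Zfacts}, $F_\star(-\sigma\log L)$ is negligible. By \eqref{uppertail}, $1-F_L(2\log L)\le CL^{-2}$. Use \eqref{weighted} for $-\sigma\log L\le z\le2\log L$, and monotonicity for other $z$. This gives $\sup_z|F_L-F_\star|\lesssim L^{2\sigma-5/9}$.
\end{proof}

\section{Preliminaries: soups, Bessel processes and barriers}\label{sec:prelim}

\subsection{Occupation fields}
In case (D), let $D$ be the unit disc, $D_0$ the closed disc of radius $1/e$, and $\Lambda=S_{\gamma_0}$. In case (S), let
\[
D=\bM\setminus\{|w_o|\le\delta^2\},\qquad D_0=\bM\setminus\{|w_o|<\delta\},\qquad\Lambda=\{x:d(x,o)\ge\sqrt\delta\}.
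\]
In the \emph{surface soup}, paths arrive at rate $1/(2\log(1/\delta))$, start uniformly on $\partial D_0$, and stop on $\partial D$. In both cases $\bP_u$ is the law of the soup at time $u$, and $G$ is the Green function of $D$, normalized so that
\begin{equation}\label{green}
G(x,x')=\log(1/d(x,x'))+O(\log(1/\delta)),\qquad x,x'\in D_0 .
\end{equation}
In case (S) this follows from the maximum principle for $G(x,\cdot)-G_\bM(x,\cdot)+G_\bM(o,\cdot)$. In a chart the regular part of $G$ is harmonic, so its gradient is $O(1/\delta)$ within distance $\delta$ of $\Lambda$.

The rates are chosen so that the rate times the average of $2G(\cdot,x)$ over $\partial D_0$ equals $1$ for every $x\in D_0$. Optional stopping for $G(x,\cdot)$ then shows that, for a small ball centered at $x\in\Lambda$,
\begin{equation}\label{cap}
\bP_u(\text{the ball is unvisited})=e^{-u/2R},
\end{equation}
where $R$ lies between the extreme values of $G(x,\cdot)$ on the boundary of the ball.

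We use measures $\sigma$ on $D_0$ that are linear combinations of circle measures and measures with bounded density. Let $\ell(\sigma)=\ell_u(\sigma)$ be the sum, over the paths of the soup, of the additive functional with potential $2G\sigma$. If $\sigma$ has density $f$, this is $2\pi$ times the time integral of $f$. Put $\ell(x,j)=\ell(\rho_{x,j})$. The formulas of Campbell and Kac give, when $\|G|\sigma|\|_\infty<\frac12$,
\begin{equation}\label{kac}
\log\bE_ue^{\ell(\sigma)}=u\sum_{m\ge1}2^{m-1}\int G(x_1,x_2)\cdots G(x_{m-1},x_m)\,\sigma(dx_1)\cdots\sigma(dx_m).
\end{equation}
In particular, if $\sigma\ge0$ has mass $|\sigma|$ and $|\theta|\,\|G\sigma\|_\infty\le\frac14$, then
\begin{equation}\label{mgf}
\log\bE_ue^{\theta(\ell(\sigma)-u|\sigma|)}\le4u\theta^2|\sigma|\,\|G\sigma\|_\infty .
\end{equation}

Let $\phi$ be a GFF with covariance $G$, independent of the soup. For any finite family of measures $\sigma$, there is a coupling with a second GFF $\tphi$ of covariance $G$ such that
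\begin{equation}\label{iso}
\ell(\sigma)+\wick{\phi^2}(\sigma)=u\sigma(D)+2\sqrt u\,\tphi(\sigma)+\wick{\tphi^2}(\sigma).
\end{equation}
Indeed, Gaussian integration shows that for small $\sigma$ the exponential moment of the right side is $\bE\exp(\wick{\phi^2}(\sigma))$ times the exponential of \eqref{kac}. The two sides thus have the same joint law, and we glue them using regular conditional laws. We keep the symbol $\bP_u$ for this coupling.

For a circle, \eqref{iso} reads
\begin{equation}\label{isocircle}
\ell(x,j)+\phi_j(x)^2+\Theta=(\sqrt u+\tphi_j(x))^2+\tilde\Theta ,
\end{equation}
where $\Theta$ is the circle average of $\wick{(\phi-\phi_j(x))^2}$, and $\tilde\Theta$ is defined likewise. For $x\in\Lambda$ and $j\ge g$, the covariance of $\phi-\phi_j(x)$ on the circle is $-\log|e^{i\alpha}-e^{i\alpha'}|+o(1)$. Hence $\|\Theta\|_2,\|\tilde\Theta\|_2\le C$. We often use that a Gaussian polynomial $X$ of degree at most two satisfies \cite[Chapter 6]{Jan}
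\begin{equation}\label{chaos}
\bP(|X|>r\|X\|_2)\le Ce^{-cr}.
\end{equation}

\begin{lemma}\label{cont}
Let $u\le5L^2$ and $2g\le j\le L$. If $x,x'\in\Lambda$ lie in one piece and $|w_x(x')|\le e^{-j-g}$, then $\bP_u(|\ell(x,j)-\ell(x',j)|>e^{-g/8})\le e^{-L^3}$.
\end{lemma}
\begin{proof}
Let $\sigma=\rho_{x,j}-\rho_{x',j}$. For $p=1,2$, the integral of $G(y,\cdot)^p$ over either circle is $\frac12$-H\"older in $y$, in units of $e^{-j}$, with constant $L^C$. Hence $\iint G^p\,d\sigma\,d\sigma\le L^Ce^{-g/2}$. The three Gaussian polynomials in \eqref{iso} thus have $L^2$ norms at most $L^Ce^{-g/4}$. Now apply \eqref{chaos}.
\end{proof}

\subsection{An approximate Ray--Knight theorem}
Around $x$, a \emph{$j$-excursion} is one of the successive parts of a path that start on reaching level $j+1$ and end on reaching level $j$. Let $\FF_{x,j}$ be generated by the soup with its $j$-excursions erased and their endpoints kept. It contains the trace outside the disc of level $j$, and $\ell(\sigma)$ for $\sigma$ supported outside the open disc.

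Under $\mathbf E_{j,v}$, let $(\ell_i)_{i\ge j}$ be a squared Bessel process of dimension $0$ with $\ell_j=v$.

\begin{lemma}\label{RK}
Let $u\le5L^2$, $x\in\Lambda$ and $2g\le j\le j'\le L+1$. Let $X\in[0,1]$ be $\FF_{x,j-g}$-measurable, and let $\Psi\in[0,1]$ be a function of $(\ell(x,i))_{j\le i\le j'}$. Let $A$ be an event determined by the trace in the disc of level $j'+g$. Denote by $q_A(v)$ the probability that the disc soup at time $v$ realizes the image of $A$ under $e^{j'}w_x$. Then
\[
\bE_u[X\Psi\mathbf 1_A]=(1+O(e^{-g/2}))\,\bE_u\big[X\,\mathbf E_{j,\ell(x,j)}[\Psi\,q_A(\ell_{j'})]\big]+O(e^{-L^2}).
\]
\end{lemma}
Applying the lemma twice shows that, with the same errors, $\mathbf 1_A$ may be replaced on the left by $q_A(\ell(x,j'))$.

\begin{proof}
Up to a time change, which affects neither traces nor the $\ell(x,i)$, the paths are planar Brownian motions in the coordinate $w_x$. Fix $k\in\{j-g,j'\}$. Given $\FF_{x,k}$, the $k$-excursions are independent Brownian paths conditioned on their exit points.

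Call a $k$-excursion \emph{deep} if it reaches level $k+g$. Its \emph{core} is the list of its crossings from level $k+g$ to level $k+g-1$. A \emph{free core} is the core of a path started uniformly on level $k+g$ and stopped on level $k$.

By separation of variables, a path from level $k+1$, conditioned to reach level $k+g$ before level $k$, arrives with angular density
\begin{equation}\label{fourier}
1+g\sum_{m\ne0}\frac{\sinh m}{\sinh mg}e^{im\alpha}=1+O(ge^{-g}).
\end{equation}
By inversion, the same holds for the exit point of a deep excursion given its core. By Bayes' rule, given $\FF_{x,k}$ and the set of deep excursions, the cores are independent and each has density $1+O(ge^{-g})$ with respect to a free core.

The $k$-excursions add independent exponential variables of mean $2$ to $\ell(x,k+1)$. By \eqref{mgf} with $\theta=c/L$, there are at most $L^4$ of them, except with probability $e^{-cL^3}$. Thus the cores may be replaced by the same number of independent free cores, within the errors of the statement.

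We first do this for $k=j'$, noting that $X\Psi$ is $\FF_{x,j'}$-measurable. It replaces $\mathbf 1_A$ by $p_A(N)$, where $N$ is the number of deep $j'$-excursions and $p_A(N)$ is the probability of $A$ for $N$ free cores.

Next, $\Psi p_A(N)$ and $\ell(x,j)$ are functions of the cores for $k=j-g$, and we replace those by free ones. For free cores, $\ell(x,i)$ is the local time at $i$ of the linear Brownian motions $\log(1/|w_x|)$. By the Ray--Knight theorem and excursion theory \cite[Chapters XI--XII]{RY}, it is a squared Bessel process of dimension $0$ for $i\ge j$. Moreover, given its values up to $j'$, the variable $N$ is Poisson with mean $\ell(x,j')/2g$.

The disc soup at time $v$ has a Poisson$(v/2g)$ number of free cores at level $g$. So averaging $p_A(N)$ gives $q_A(\ell(x,j'))$. What remains is $X$ times a function of $\ell(x,j)$, and we undo the second replacement.
\end{proof}

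Put $Y_x(j)=\sqrt{\ell(x,j)}-2(L-j)$. For the Bessel process put $\eta_j=\sqrt{\ell_j}$ and $Y(j)=\eta_j-2(L-j)$. Its Laplace transform is $\mathbf E_{j,v}e^{-\theta\ell_{j+s}}=\exp(-\theta v/(1+2\theta s))$. Given $Y(j)=r$, this yields
\begin{equation}\label{absorb}
\mathbf P(\ell_{L+1}=0)\le C\exp\Big(-2(L-j)-2r-\frac{(r-2)^2}{2(L+1-j)}\Big).
\end{equation}
Chernoff's bound gives $\mathbf P(\eta_{j+s}\le\eta_j-x)\le e^{-x^2/2s}$ for $x\ge0$. Integrating this, for $s\le L$ and $x\ge0$,
\begin{equation}\label{chernoff}
\mathbf E\,e^{-2Y(j+s)}\le CLe^{-2r-2s},\qquad
\mathbf E[e^{-2Y(j+s)};Y(j+s)\le r-x]\le CLe^{-2r-2s-x^2/2s}.
\end{equation}
By Girsanov's theorem, on paths that are not absorbed, the law of $Y$ on $[j,j+s]$ has the following density with respect to Brownian motion started at $r$:
\begin{equation}\label{girsanov}
\Big(\frac{\eta_j}{\eta_{j+s}}\Big)^{1/2}\exp\Big(2(Y(j+s)-r)-2s-\frac38\int_j^{j+s}\eta_i^{-2}di\Big).
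\end{equation}

\subsection{Crude first moments}
Let $|y|\le b\sqrt L$ and $\sft=(2L+y)^2$. Put
\[
\mathcal I=\{u:|\sqrt u-\sqrt\sft|\le g/10\},\qquad \Delta_x=\sqrt{\ell(x,2g)}-\sqrt\sft .
\]
Then $Y_x(2g)=y+4g+\Delta_x$. Since $|\sqrt\ell-\sqrt u|\le|\ell-u|/\sqrt u$, \eqref{mgf} gives
\begin{equation}\label{crudetop}
\bE_ue^{4|\Delta_x|}\le e^{Cg},\qquad u\in\mathcal I .
\end{equation}

Fix a maximal $\vep/2$-separated subset of $\Lambda$, called the \emph{net}. A net point is a \emph{hole} if the closed ball of radius $\vep/2$ around it is unvisited. Let $\HH$ be the set of holes. Every uncovered point of $\Lambda$ is within $\vep/2$ of a hole, and $x\in\HH$ implies $\ell(x,L+1)=0$. Let $\BB_x(n)$ be the event that $Y_x(j)\ge-a$ for all integers $j\in[2g,n]$.

\begin{lemma}\label{crude}
The following hold under $\bP_u$ for $u\in\mathcal I$.
\begin{enumerate}
\item[(i)] Each net point is a hole with probability at most $e^{-2L-2y+g/4}$.
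\item[(ii)] $\bE_ue^{-2Y_x(j)}\le e^{-2j-2y+Cg}$ for $x\in\Lambda$ and $2g\le j\le L$.
\item[(iii)] Fix at most $e^{3L}$ points of $\Lambda$. The probability that $\BB_x(L)$ fails for one of them is at most $e^{-2y-a}$.
\item[(iv)] Let $2g\le j\le L/2$. The expected number of holes $x$ that have $Y_x(j)\ge a/2$ and another hole at a distance in $[e^{-j-2b},e^{-j+2b}]$ is at most $e^{-2y-a/4}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) follows from \eqref{green}, \eqref{cap} and $u/2R\ge2\sqrt u-2R$. For (ii), apply Lemma \ref{RK} from level $2g$, noting that $e^{-2Y}\le e^{4L}$. Then use \eqref{chernoff} and \eqref{crudetop}.

For (iii), take at each integer level $j$ an $e^{-j-g}$-net of $\Lambda$ within each piece, with at most $Ce^{2j+2g}$ points in all. By Lemma \ref{cont}, off an event of probability $e^{-L^2}$, a failure at level $j$ forces $Y_{x'}(j)<1-a$ at one of these points. By (ii), each such event has probability at most $e^{-2j-2y-2a+Cg}$. Sum over $x'$ and $j$.

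For (iv), let $j^*=j+3b$, and first count the holes with $Y_x(j^*)\ge a/4$. For $x'$ at the stated distance from $x$, the event $\{x'\in\HH\}$ lies in $\FF_{x,j^*-g}$. By Lemma \ref{RK} and \eqref{absorb},
\[
\bP_u(x,x'\in\HH,\ Y_x(j^*)\ge a/4)\le C\,\bP_u(x'\in\HH)\,e^{-2(L-j^*)-a/2}+Ce^{-L^2}.
\]
There are at most $Ce^{2L}e^{2(L-j)+4b}$ pairs. By (i), they contribute at most $e^{-2y+11b-a/2}$.

For the remaining holes, $Y_x(j^*)\le Y_x(j)-a/4$. By Lemma \ref{RK}, \eqref{absorb}, \eqref{chernoff} and (ii), each net point is such a hole with probability at most $e^{-2L-2y+Cg-a^2/96b}$.
\end{proof}

\subsection{From soup time to real time}
In case (S), let $\mu$ be the normalized area measure on $D_0$. Then $T_u:=\ell_u(\mu)$ is a compound Poisson process with mean $u$. Let $\mathsf n$ be its L\'evy measure. For $K\subset\Lambda$, let $u_K$ be the first soup time at which $K$ has no uncovered point.

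\begin{lemma}\label{couple}
The Brownian motion and the surface soup can be coupled so that $|\CC(K)-T_{u_K}|\le2a$, except with negligible probability.
\end{lemma}
\begin{proof}
Cut the motion at its alternating visits to $\partial D_0$ and $\partial D$. Given the past, each such arrival at $\partial D_0$ is uniform up to $C\delta$ in total variation. So, except with probability $CL^3\delta$, the first $L^3$ parts from $\partial D_0$ to $\partial D$ can be taken to be the first $L^3$ paths of the soup. The other parts do not enter the interior of $D_0$.

The expected time spent outside $D_0$ in these cycles is at most $CL^3\delta$, and $|D_0|=|\bM|-O(\delta^2)$. Except with negligible probability, three further facts hold: $u_K\le5L^2$, by \eqref{cap}; fewer than $L^3$ paths arrive by time $5L^2$; and none of them makes $T$ jump by more than $a$, by \eqref{mgf} with $\theta=c/g$. The claim follows.
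\end{proof}

The isomorphism holds at a fixed $u$, whereas we want to fix $T_u$. We therefore randomize $u$. Put
\[
\vartheta(s)=\frac1{1+e^{(\sft-s)/b}},\qquad\chi(s)=\int\big(\vartheta(s+\tau)-\vartheta(s)\big)\,\mathsf n(d\tau).
\]
We have $|\vartheta''|\le\vartheta'/b$ and $\int\tau\,\mathsf n(d\tau)=1$. By \eqref{mgf}, $\int(e^{\tau/b}-1)\,\mathsf n(d\tau)\le2/b$. Hence
\begin{equation}\label{chi}
\int\chi=1,\qquad|\chi'|\le\chi/b,\qquad0<\chi(s)\le e^{-|s-\sft|/b}.
\end{equation}
Let $\xi=\tphi(\mu)$ and $\Xi=\wick{\tphi^2}(\mu)-\xi^2$. By \eqref{iso},
\[
\mathcal T:=T_u+\wick{\phi^2}(\mu)=(\sqrt u+\xi)^2+\Xi .
\]
By \eqref{green}, $\Var\xi$, $\|\Xi\|_2$ and $\|\wick{\phi^2}(\mu)\|_2$ are all $O(g)$.

Using the Markov property of $h$, sample it given $\tphi$ so that $h(\sigma)=-\tphi(\sigma)+h(\sigma')$ for every $\sigma$ of zero mass. Here $\sigma'$ is the balayage of $\sigma$ onto $\partial D$. Define the finite measure
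\[
\bQ[\,\cdot\,]:=\int_{\mathcal I}\bE_u[\chi(\mathcal T)\,\cdot\,]\,du .
\]
In case (D), put $\bQ=\bP_\sft$ and $\psi=\tphi$. As $|\mathcal I|\le L^2$, upper bounds that hold for all $u\in\mathcal I$ hold under $\bQ$ with an extra factor $L^2$.

\begin{lemma}\label{Q}
The measure $\bQ$ has the following properties.
\begin{enumerate}
\item[(a)] Lemma \ref{RK} holds with $\bQ$ in place of $\bE_u$.
\item[(b)] The $\bQ$-marginal of $\psi$ is within $Cg/L$ of the law of $\psi$ in total variation. In case (D) the two coincide.
\item[(c)] Fix at most $e^{3L}$ pairs $(x,j)$ with $x\in\Lambda$ and $j\ge g$. There is an event $\mathcal R$ with $\bQ(\mathcal R^c)\le e^{-b}$ on which
$\sqrt u+\tphi_j(x)=\sqrt\sft+\psi_j(x)+O(a^2/L)$ for all of them. In case (D), $\mathcal R$ is the sure event.
\item[(d)] $\bQ[e^{-2\Delta_x};|\Delta_x|\le b]\le Ce^{4g}$ for $x\in\Lambda$.
\item[(e)] In case (S), up to negligible terms,
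$\bP(\CC(K)\le\sft-2a^2)\le\bQ(u\ge u_K)\le\bP(\CC(K)\le\sft+2a^2)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Parts (a)--(c) need proof only in case (S).

(a) By \eqref{mgf} with $\theta=e^{3g/2}$, the part of $T_u$ spent in a given disc of level $g$ exceeds $e^{-g}$ with probability at most $\exp(1-e^{g/2})$. Off this event, by \eqref{chi}, $\chi(\mathcal T)$ is within a factor $1+O(e^{-g})$ of a variable measurable with respect to $\phi$ and $\FF_{x,j-g}$. Condition on $\phi$ and absorb this variable into $X$. The additive error in the proof of Lemma \ref{RK} is $e^{-cL^3}$, which allows for the integration over $u$.

(b) The density of $(\tphi,h)$ under $\bQ$ is $\int_{\mathcal I}\chi(\mathcal T)\,du\le L^2$. For fixed $\tphi$,
\begin{equation}\label{jac}
du=\frac{\sqrt u}{\sqrt u+\xi}\,d\mathcal T .
\end{equation}
If $|\xi|\le g/20$ and $|\Xi|\le a$, then $\mathcal T$ sweeps an interval containing $[\sft-L,\sft+L]$, and the density is $1+O(g/L)$. These two conditions fail with negligible probability.

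(c) The computation behind \eqref{fourier} shows that the hitting law of $\partial D$ from any point of $D_0$ has density $1+O(\sqrt\delta)$. For $\sigma=\rho_{x,j}-\mu$, the variable $\tphi_j(x)-\xi+h_j(x)=h(\sigma')+h(\mu)$ therefore has variance at most $\sqrt\delta$.

Let $\mathcal R$ be the event that all these variables are at most $1/L$ in modulus, and that $|\xi|\le b$, $|\Xi|\le a^2$ and $|\mathcal T-\sft|\le a^2$. On $\mathcal R$ we have $\sqrt u+\xi=\sqrt\sft+O(a^2/L)$. The bound on $\bQ(\mathcal R^c)$ follows from Gaussian tails, \eqref{chaos} and \eqref{chi}.

(d) At level $2g$, the variables $\phi_{2g}(x)^2$, $|\Theta|$ and $|\tilde\Theta|$ are at most $a^2$, off an event of mass $e^{-b}$. By \eqref{crudetop} and Cauchy--Schwarz, this event and $\mathcal R^c$ contribute at most $1$. Elsewhere on $\{|\Delta_x|\le b\}$, \eqref{isocircle} gives $\Delta_x\ge\psi_{2g}(x)-1$. By \eqref{jac}, the restriction of $\bQ$ to $\mathcal R$ gives $\psi$ a density at most $2$. Finally, $\bE e^{-2\psi_{2g}(x)}\le Ce^{4g}$.

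(e) The mass that would be added by integrating over $u\notin\mathcal I$ is negligible. When $|\xi|\le g/20$ and $|\Xi|\le a$, this follows from \eqref{chi}. Otherwise use $\int_0^\infty\chi(\mathcal T)\,du\le C(\sft+\xi^2+|\Xi|)$.

Now let $W=\wick{\phi^2}(\mu)$, which is independent of the soup. The process $\vartheta(T_u+W)-\int_0^u\chi(T_s+W)\,ds$ is a martingale, so
\[
\bE\int_{u_K}^\infty\chi(T_u+W)\,du=\bE[1-\vartheta(T_{u_K}+W)].
\]
We have $|W|\le a$ except with negligible probability. Also, $1-\vartheta(s)$ differs negligibly from $\mathbf 1_{s\le\sft}$ when $|s-\sft|\ge a^2$. Lemma \ref{couple} finishes the proof.
\end{proof}

\subsection{A ballot estimate}
\begin{lemma}\label{ballot}
For $x\in\Lambda$, an integer $n\in[a^2,L-2a]$ and $r\ge-a$,
\[
\bQ\big(\BB_x(n),\,Y_x(n)\in[r,r+1]\big)\lesssim\sqrt{\frac L{L-n}}\;e^{2r-2y-2n}\Big(\frac{(1+y_+)(1+r_+)}{n^{3/2}}e^{-\frac{(r-y)^2}{4n}}+L^{-10}\Big).
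\]
\end{lemma}
\begin{proof}
By Lemma \ref{Q}(a), we may run the Bessel process from $Y(2g)=y':=y+4g+\Delta_x$. On the event considered, $\eta_n\ge L-n$. So the density \eqref{girsanov} is at most
\[
C(1+|\Delta_x|)\sqrt{L/(L-n)}\;e^{2r-2y-2n}\,e^{-4g-2\Delta_x}.
\]
By \eqref{crudetop}, the contribution of $|\Delta_x|>b$ is absorbed by the term $L^{-10}$.

Let $|\Delta_x|\le b$, so that $|y'-y|\le2b$. A Brownian motion that is above $-a$ at integer times stays above $-2a$, except with probability $ne^{-2a^2}$. The Dirichlet heat kernel of the half-line satisfies $p_t^+(s,s')\le Css't^{-3/2}e^{-(s-s')^2/2t}$. This gives the factor in parentheses. Conclude with Lemma \ref{Q}(d).
\end{proof}

\section{The heat equation: Proof of Proposition \ref{first}}\label{sec:first}
This section concerns case (D). Define
\[
H_\gamma(t,y):=(t+y_+/2)^{-1/2}e^{2\gamma+2y}q_\gamma(t,y),\qquad H(t,y):=H_{4\log^2t}(t,y).
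\]

\begin{lemma}\label{apriori}
For $t$-admissible $\gamma$ and all $y$, we have $H_\gamma(t,y)\le Ce^{-y_+^2/4t}$ and $H_\gamma(t,y)\lesssim(1+y_+)t^{-3/2}$. In particular, $H_\gamma\lesssim1/t$.
\end{lemma}
\begin{proof}
Take $L=t$ and $\gamma_0=\gamma$. The net has at most $Ce^{2L-2\gamma}$ points, and \eqref{cap} holds for a hole with $R\le L+1$. This gives the first bound. Together with $q_\gamma\le1$, it also gives the second bound when $|y|>b\sqrt L$.

Otherwise let $J=\lfloor L-2a\rfloor$. Use Lemma \ref{RK} and \eqref{absorb} at level $J$, and sum Lemma \ref{ballot} over $r$. The Gaussian factor in \eqref{absorb} has variance $O(a)$, so
\[
\bP_\sft(x\in\HH,\ \BB_x(J))\lesssim(1+y_+)L^{-1}e^{-2L-2y}.
\]
Sum over the net and add the bound of Lemma \ref{crude}(iii).
\end{proof}

\begin{lemma}\label{heat}
Let $y\ge a$ and $b/4\le s\le b$. If $\gamma$ is $t$-admissible and $\gamma'$ is $(t-s)$-admissible, then
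\[
H_\gamma(t,y)=\mathbf E_yH_{\gamma'}(t-s,B_s)+\tO(t^{-3}).
\]
\end{lemma}
\begin{proof}
Take $L=t$ and $\gamma_0=\gamma$. For $y>b\sqrt L$ both sides are negligible, so let $y\le b\sqrt L$. Consider the grid squares of side $e^{-s-\gamma'}$ contained in $S_\gamma$. Let $N$ be the number of them that contain an uncovered point.

Call a net point \emph{marginal} unless it lies in one of these squares, farther than $e^{-s-\gamma'-g}$ from its boundary. Marginal points form a fraction $O(e^{-g})$ of the net. Now $N$ differs from the indicator of the event defining $q_\gamma(L,y)$ by at most
\[
4\,\#\{\text{marginal holes}\}+\#\{\text{holes with another hole at distance at least }e^{-2b}\}.
\]
The mean of the first count is a negligible multiple of $e^{-2\gamma-2y}$, by Lemma \ref{crude}(i). The same holds for the second count. Indeed, holes with $Y_x(2g)\ge a/2$ are handled by Lemma \ref{crude}(iv). The others have $\Delta_x<-a/2$, and by Lemma \ref{RK}, \eqref{absorb} and \eqref{crudetop} their mean number is at most $e^{-2y-a+Cg}$.

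It remains to compute $\bE N$. Apply Lemma \ref{RK} with $j=2g$ and $j'=s$. Up to its errors, the square centered at $x$ contributes $\bE\,\Phi(\ell(x,2g))$, where
\[
\Phi(v)=\mathbf E_{2g,v}\,q_{\gamma'}(L-s,Y(s)).
\]
The branching property of squared Bessel processes gives $e^{-r}\Phi(v)\le\Phi(v+r)\le\Phi(v)$ for $r\ge0$. Since $|x|\le e^{-3g}$, Lemma \ref{cont} lets us replace $\ell(x,2g)$ by $\ell(0,2g)$. By the Ray--Knight theorem, the latter is exactly the value at time $2g$ of the squared Bessel process started from $\sft$ at time $0$. Hence, with $Y(0)=y$,
\[
\bE N=(1+O(e^{-g/8}))\,e^{2s+2\gamma'-2\gamma}\,\mathbf E\,q_{\gamma'}(L-s,Y(s))+O(e^{-L^2/2}).
\]
Paths on which $\eta$ drops below $L$ have probability at most $e^{-cL^2/b}$. On the others apply \eqref{girsanov}, where the integral is $O(b/L^2)$. The remaining factors are those in the definition of $H$, except on the negligible event $\{B_s<0\}$. Since $H_{\gamma'}\lesssim1/L$, the lemma follows.
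\end{proof}

In particular, for $t$-admissible $\gamma$,
\begin{equation}\label{gammafree}
H_\gamma(t,y)=H(t,y)+\tO(t^{-3}),\qquad y\ge a .
\end{equation}

\begin{lemma}\label{stop}
If $\tau\le3t/4$ is a stopping time and $B\ge2a$ on $[0,\tau]$, then
$H(t,y)=\mathbf E_yH(t-\tau,B_\tau)+\tO(t^{-2})$.
\end{lemma}
\begin{proof}
Let $s=b/3$ and $\tau'=s(\lceil\tau/s\rceil+1)$. This is a stopping time with values in $s\mathbb N$, and $b/3\le\tau'-\tau\le2b/3$. Except with negligible probability, $B\ge a$ on $[0,\tau']$. Applying Lemma \ref{heat} to each step of length $s$ before $\tau'$ gives $H(t,y)=\mathbf E_yH(t-\tau',B_{\tau'})+\tO(t^{-2})$. Apply it once more between $\tau$ and $\tau'$.
\end{proof}

Let $P^+_t$ be the Dirichlet heat semigroup on $(0,\infty)$, and put $H_0(t,y)=t^{-3/2}ye^{-y^2/2t}$.

\begin{lemma}\label{duhamel}
Let $1<\alpha<2$. Let $\EE(t)=\EE(t,\cdot)$, $t_0\le t\le t_1$, be functions on $(0,\infty)$ with $|\EE(t,y)|\le Ce^{-y^2/4t}$ and $\|\EE(t_0)\|_\infty\lesssim t_0^{-3/2}$. Suppose that
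\begin{equation}\label{rec}
\|\EE(t)-P^+_{t-s}\EE(s)\|_\infty\lesssim t^{-\alpha}\qquad\text{for }\ t_0\vee(t/4)\le s\le t/2 .
\end{equation}
Put $\sfk(t)=\sqrt{2/\pi}\int_0^\infty y\,\EE(t,y)\,dy$. Then, for $2t_0\le t\le t'\le t_1$,
\[
|\sfk(t)-\sfk(t')|\lesssim t^{1-\alpha},\qquad\|\EE(t)-\sfk(t)H_0(t)\|_\infty\lesssim t^{-\alpha}+t_0^{1/2}t^{-2}.
\]
\end{lemma}
\begin{proof}
The difference $R$ in \eqref{rec} also satisfies $|R(y)|\le Ce^{-y^2/4t}$. Hence $\int y^p|R|\lesssim t^{(p+1)/2-\alpha}$ for $p=1,3$. The semigroup preserves first moments, so $|\sfk(t)-\sfk(s)|\lesssim t^{1-\alpha}$. Summing along geometric sequences from $t/2$ gives the first claim.

For the second, choose $t_0=s_0<\dots<s_m=t$ with ratios in $[2,4]$. Put $R_0=\EE(t_0)$ and $R_i=\EE(s_i)-P^+_{s_i-s_{i-1}}\EE(s_{i-1})$. Then
\[
\EE(t)=\sum_iP^+_{t-s_i}R_i,\qquad \sfk(t)=\sqrt{2/\pi}\,\sum_i\int_0^\infty xR_i(x)\,dx .
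\]
For $s\le t/2$, Taylor's formula gives, uniformly in $y$,
\[
p^+_{t-s}(y,x)=\sqrt{2/\pi}\,xH_0(t,y)+O\big((x^3+sx)t^{-2}\big).
\]
The resulting error is $\tO(t_0^{1/2}t^{-2})$ for $i=0$ and $\tO(s_i^{2-\alpha}t^{-2})$ for $0<i<m$. For $i=m$, both $R_m$ and $H_0\int xR_m$ are $\tO(t^{-\alpha})$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{first}]
Let $t/4\le s\le t/2$ and $y>0$. If $y\ge2a$, use Lemma \ref{stop}, stopping at time $t-s$ or on reaching $2a$. With Lemma \ref{apriori} this gives
\[
H(t,y)=\mathbf E_y\big[H(s,B_{t-s});\ \min_{[0,t-s]}B>2a\big]+\tO(t^{-3/2}).
\]
For $y<2a$ the same formula follows from Lemma \ref{apriori} alone. By optional stopping, $\mathbf E_y[1+B_{t-s};0<\min B\le2a]\le1+2a$. So the barrier $2a$ may be lowered to $0$ at a cost $\tO(t^{-3/2})$.

Thus Lemma \ref{duhamel} applies to $H$ with $\alpha=3/2$, a fixed $t_0$ and arbitrary $t_1$. The limit $\kappa:=\lim_{t\to\infty}\sfk(t)\ge0$ exists, and
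\begin{equation}\label{Hfirst}
H(t,y)=\kappa H_0(t,y)+\tO(t^{-3/2}),\qquad y\ge0 .
\end{equation}
With \eqref{gammafree}, this proves the proposition for $a\le y\le t$. For other $y$ it follows from Lemma \ref{apriori}.
\end{proof}

\section{Gaussian comparison: Proof of Proposition \ref{compare}}\label{sec:compare}
Put $y=z-\nu$, $a_*=\log^6L$ and $f(v)=(\kappa v+\sfc)_+$. Until Step 4 we keep only the cells contained in $\Lambda$. Let $K$ be their union. A quantity is called \emph{small} if it is a negligible multiple of $\omega$.

Let $A_i$ be the event that cell $i$ contains an uncovered point. With $q_{A_i}$ as in Lemma \ref{RK} for $j'=n$, set
\[
\ell_i=\ell(x_i,n),\qquad q_i=q_{A_i}(\ell_i),\qquad k_i=L-n+\log\lambda(x_i),\qquad v_i=\sqrt{\ell_i}-2k_i+\nu .
\]
In the coordinate $e^nw_{x_i}$, an $\vep$-ball centered in cell $i$ lies between discs of radii $\exp(-k_i\pm e^{-n/2})$. So \eqref{hyp} and Proposition \ref{first} give
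\begin{equation}\label{qi}
e^{2\gamma+2v_i}q_i\lesssim1+(v_i)_+,\qquad
|e^{2\gamma+2v_i}q_i-f(v_i)|\lesssim\sfe+\frac{|v_i|(n+v_i^2)}L+\mathbf 1_{v_i\le2a_*}.
\end{equation}

\smallskip\noindent{\bf Step 1: first moments.}
Write $\phi_i,\tphi_i,\Theta_i,\tilde\Theta_i$ for the variables of \eqref{isocircle} at $(x_i,n)$. Let $\mathcal G$ be the event that $\mathcal R$ and all the $\BB_{x_i}(n)$ occur, and that all these variables are at most $C_0n$ in modulus. If $C_0$ is large, then $\bQ(\mathcal G^c)$ is small, by Lemmas \ref{crude}(iii) and \ref{Q}(c), Gaussian tails and \eqref{chaos}. On $\mathcal G$ we have $|v_i|\le Cn$. For $\varphi\ge0$ define
\[
\Sigma[\varphi]=\sum_i\bQ\big[e^{-2\gamma-2v_i}\varphi(v_i);\ \BB_{x_i}(n),\ v_i\le L\big].
\]
We have $v_i=Y_{x_i}(n)+\frac12\log L+O(1)$, and there are at most $C|\Lambda|e^{2n+2\gamma}$ cells. Summing Lemma \ref{ballot} over $r$ therefore gives
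\begin{equation}\label{Sigma}
\Sigma[\mathbf 1_{v\le2a_*}]\lesssim\omega n^{-3/2},\qquad\Sigma[|v|^p]\lesssim\omega n^{(p-1)/2}\quad(p=0,1,3).
\end{equation}

\smallskip\noindent{\bf Step 2: Poisson approximation.}
This step is a form of the Chen--Stein method \cite{AGG}. Put $I_i=\mathbf 1_{A_i}\mathbf 1_{v_i\ge a_*}$ and $\bar I_i=q_i\mathbf 1_{v_i\ge a_*}$. By \eqref{qi}, $\bar I_i\le e^{-a}$. By Lemma \ref{Q}(a), \eqref{qi} and \eqref{Sigma},
\[
\sum_i\bQ\big(A_i,\ \BB_{x_i}(n),\ v_i<a_*\big)\lesssim\omega n^{-3/2}.
\]
Hence $\bQ(\bigcap_iA_i^c)=\bQ[\prod_i(1-I_i)]+\tO(\omega n^{-3/2})$. By Lemmas \ref{crude}(i) and \ref{Q}(a),
\begin{equation}\label{total}
\sum_i\bQ[I_i+\bar I_i]\le CL^3e^{g/4}\omega .
\end{equation}

Now replace the factors $1-I_i$ by $1-\bar I_i$, one at a time. Write $j\sim i$ if $j\ne i$ and $d(x_i,x_j)\le e^{-n+2g}$. The $i$-th replacement changes the expectation by $\bQ[(I_i-\bar I_i)\Pi_i\Pi_i']$. Here $\Pi_i'$ is the product of the current factors with $j\sim i$, and $\Pi_i$ is the product of the other factors with $j\neq i$.

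The variable $\Pi_i$ is $\FF_{x_i,n-g}$-measurable. So Lemma \ref{Q}(a) and \eqref{total} show that $\sum_i|\bQ[(I_i-\bar I_i)\Pi_i]|$ is small. The cost of removing the factors $\Pi_i'$ is at most
\[
\sum_i\sum_{j\sim i}\bQ[I_i\bar I_j+\bar I_iI_j+\bar I_i\bar I_j]+\sum_i\bQ(I_i=I_j=1\text{ for some }j\sim i).
\]
Each cell has at most $e^{Cg}$ neighbors and $\bar I_j\le e^{-a}$. So the first sum is small by \eqref{total}.

For the second sum, call a net point marginal unless it lies in a cell, farther than $e^{-n-\gamma-g}$ from its boundary. Marginal points form a fraction $O(e^{-g})$ of the net, so the $\bQ$-mean number of marginal holes is small. Suppose that $I_i=I_j=1$ with $j\sim i$. Let $x$ be a hole within $\vep/2$ of an uncovered point of cell $i$. If $x$ is not marginal, it lies in cell $i$ and has another hole at a distance in $[e^{-n-2b},e^{-n+2b}]$. Moreover $Y_x(n)\ge a/2$, off the exceptional events of Lemma \ref{cont}. By Lemma \ref{crude}(iv), the second sum is small.

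Finally, $|\prod(1-\bar I_i)-e^{-\sum\bar I_i}|\le e^{-a}\sum\bar I_i$. Combining these estimates with \eqref{qi} and \eqref{Sigma},
\begin{equation}\label{step2}
\bQ\Big(\bigcap_iA_i^c\Big)=\bQ\Big[\exp\Big(-\sum_ie^{-2\gamma-2v_i}f(v_i)\Big)\Big]+\omega\,\tO\Big(\frac{\sfe}{\sqrt n}+\frac1{n^{3/2}}+\frac nL\Big).
\end{equation}

\smallskip\noindent{\bf Step 3: passing to the GFF.}
Let $\tilde v_i=\sqrt u+\tphi_i-2k_i+\nu$. On $\mathcal G$, Lemma \ref{Q}(c) and \eqref{isocircle} give
\begin{equation}\label{vv}
V_i=\tilde v_i+O(a^2/L),\qquad\tilde v_i-v_i=\frac{\phi_i^2+\Theta_i-\tilde\Theta_i}{\sqrt u+\tphi_i+\sqrt{\ell_i}}\ge-1 .
\end{equation}
The denominator is at least $L$, and $f(v_i),f(V_i)\le CL$. We sort the cells into three classes.

In the first class, $\phi_i^2>an$ or $|\Theta_i|>a$. Under $\bP_u$ this event is independent of $v_i$ and has probability at most $Ce^{-ca}$. By \eqref{vv} and Lemma \ref{crude}(ii), these cells contribute a small mean, on $\mathcal G$, to both $\sum e^{-2\gamma-2v_i}f(v_i)$ and $\sum e^{-2\gamma-2V_i}f(V_i)$.

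The second class consists of the remaining cells with $|\tilde\Theta_i|>a$. For these, $|\tilde v_i-v_i|\le1$. Tilting by $e^{-2\tphi_i}$ shifts $\tphi$ by $-2G\rho_{x_i,n}$, which oscillates by at most $1$ on the circle. So $\tilde\Theta_i$ keeps a bounded $L^2$ norm under the tilt, and \eqref{chaos} gives
\[
\bE_u[e^{-2\tilde v_i};|\tilde\Theta_i|>a]\le e^{-2n-2y+Cg-ca}.
\]
These cells also contribute a small mean to both sums.

For all other cells, $V_i-v_i=\tO(n/L)$. By \eqref{Sigma}, replacing $v_i$ by $V_i$ in \eqref{step2} therefore costs $\tO(\omega n/L)$. The expression is then a function of $\psi$, and Lemma \ref{Q}(b) lets us replace $\bQ$ by $\bE$.

\smallskip\noindent{\bf Step 4: conclusion.}
In case (D), an uncovered point outside $K$ produces a marginal hole. So $\mathsf p-\bQ(\bigcap A_i^c)$ is small, which proves \eqref{eq:compare}.

In case (S), the $\vep$-neighborhood of $\bM\setminus K$ has area $O(\delta)$. By \eqref{uppertail}, $\mathsf p-\bP(\CC(K)\le\sft)$ is negligible. By Lemma \ref{Q}(e), up to negligible terms $\bP(\CC(K)\le\sft)$ lies between the values of $\bQ(\bigcap A_i^c)$ for the measures built from $\sft\pm2a^2$. Steps 1--3 apply to these measures with the same $V_i$, because the change in $\sqrt\sft$ is absorbed by the error in \eqref{vv}. Lastly, the omitted cells contribute at most $CL\delta e^{-2z}$ to the mean of the sum in \eqref{eq:compare}. \qed

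\section{The moving wall: Proof of Proposition \ref{second}}\label{sec:second}
Throughout this section $L^{1/3}\le t\le L^2$, so that $\log t$ and $\log L$ are comparable. Put $y_*=\log^5L$ and $\beta(t)=y_*-\frac12\log t$.

\smallskip\noindent{\bf Step 1: the boundary condition.}
Let $t'\in[t,2t]$. Apply case (D) of Proposition \ref{compare} with $t'$ in place of $L$ and
\[
n=\lfloor t^{2/3}\rfloor,\quad\gamma_0=\gamma=4\log^2t,\quad\nu=\tfrac12\log t',\quad z=y_*,\quad\sfc=0,\quad\sfe=1 .
\]
Hypothesis \eqref{hyp} follows from Proposition \ref{first}. The expectation in \eqref{eq:compare} does not depend on $t'$. Hence $e^{2\gamma+2y_*}q_\gamma(t',\beta(t'))$ varies by $\tO(t^{-1/3})$ as $t'$ ranges over $[t,2t]$.

By \eqref{gammafree} and Lemma \ref{apriori}, this quantity equals $t'^{3/2}H(t',\beta(t'))+\tO(1/t)$. Summing over dyadic scales up to $L^2$, we find a number $c_*=\tO(1)$, depending only on $L$, such that
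\begin{equation}\label{wall}
H(t,\beta(t))=c_*t^{-3/2}+\tO(t^{-11/6}).
\end{equation}

\smallskip\noindent{\bf Step 2: an explicit solution.}
The following functions, like $H_0$, solve $\partial_t=\frac12\partial_y^2$:
\[
H_1(t,y)=-\frac1{\sqrt{2\pi}}\int_\bR s^2\log(is)\,e^{-isy-ts^2/2}\,ds,\qquad
H_2(t,y)=t^{-3/2}\Big(1-\frac{y^2}t\Big)e^{-y^2/2t}.
\]
Here $\log(is)=\log|s|+\frac{i\pi}2\operatorname{sgn}s$, so $H_1$ is real. Put $\Upsilon=H_1(1,\cdot)$. Rescaling $s$ gives
\[
H_1(t,y)=\tfrac12\log t\;H_2(t,y)+t^{-3/2}\Upsilon(y/\sqrt t).
\]
The function $\log(is)$ is analytic for $\operatorname{Im}s<0$. Shifting the contour to $\operatorname{Im}s=-x$ gives $|\Upsilon(x)|\le C(1+x^3)e^{-x^2/2}$ for $x\ge0$. Moreover, $\Upsilon''$ is bounded and
\[
\Upsilon'(0)=-\frac1{\sqrt{2\pi}}\cdot\frac\pi2\int_\bR|s|^3e^{-s^2/2}ds=-\sqrt{2\pi}.
\]
Set $\sfc_L=c_*-\kappa y_*$ and $\widehat H=\kappa(H_0+H_1)+(\sfc_L-\kappa\Upsilon(0))H_2$. For $y\ge1$, Taylor's formula yields
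\begin{equation}\label{Hhat}
t^{3/2}\widehat H(t,y)=\kappa\Big(1-\sqrt{\frac{2\pi}t}\Big)y+\frac\kappa2\log t+\sfc_L+\tO(y^3/t).
\end{equation}

\smallskip\noindent{\bf Step 3: stability.}
Let $\EE=H-\widehat H$. For $y\ge0$, Lemma \ref{apriori} and \eqref{Hfirst} give
\begin{equation}\label{Ebounds}
|\EE(t,y)|\le Ce^{-y^2/4t},\qquad |\EE(t,y)|\lesssim t^{-3/2}.
\end{equation}
By \eqref{wall} and \eqref{Hhat}, $|\EE(t,\beta(t))|\lesssim t^{-11/6}$. Since $\widehat H$ solves the heat equation, Lemma \ref{stop} holds for $\EE$.

Let $t\ge t_0:=2L^{1/3}$. Start $B$ at $y_*$, and stop it when $B_s=\beta(t-s)$ or at time $t/2$. The probability of reaching time $t/2$ is $\tO(t^{-1/2})$. Therefore
\[
|\EE(t,y_*)|\lesssim t^{-11/6}+t^{-1/2}\,t^{-3/2}\lesssim t^{-11/6}.
\]
Use Lemma \ref{stop} again, now stopping on reaching $y_*$. It shows that the functions $\EE(t,y_*+\cdot)$ satisfy \eqref{rec} with $\alpha=11/6$.

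Apply Lemma \ref{duhamel} to them with $t_1=L^2$. By \eqref{Ebounds}, $|\sfk(L^2)|\lesssim L^{-1}$. For $t\in[L/2,2L]$ we get $|\sfk(t)|\lesssim L^{-5/6}$. Since $H_0\le C/t$, it follows that
\begin{equation}\label{Hsecond}
\sup_{y>y_*}|H(t,y)-\widehat H(t,y)|\lesssim L^{-11/6}.
\end{equation}

\smallskip\noindent{\bf Step 4: conclusion.}
Let $y=v-\nu(t)$, which exceeds $y_*$. By the definition of $H_\gamma$,
\[
e^{2\gamma+2v}q_\gamma(t,y)=e^{\sqrt{2\pi/t}}\,(1+y/2t)^{1/2}\,t^{3/2}H_\gamma(t,y).
\]
For $v\le\sqrt t$, insert \eqref{gammafree}, \eqref{Hsecond} and \eqref{Hhat}. Since $e^{\sqrt{2\pi/t}}(1-\sqrt{2\pi/t})=1+O(1/t)$, the result is $\kappa v+\sfc_L+\tO(L^{-1/3}+v^3/L)$. For $v>\sqrt t$, Proposition \ref{first} shows that the left side is $\tO(v)$, as is $\kappa v+\sfc_L$. This suffices because $v\le v^3/t$. \qed

\section{The lower tail: Proof of Corollary \ref{moments}}\label{sec:mom}
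Fix $0<\sigma<1/2$ and let $n=\lceil L^\sigma\rceil$. We claim that
\begin{equation}\label{lowertail}
\bP(\sqrt{\CC_\vep}\le2L-9n)\quad\text{is negligible.}
\end{equation}
Take the surface soup at $\sqrt u=2L-8n$, and let $\gamma=4\log^2L$. Choose $\lceil e^n\rceil$ cells of side $e^{-n-\gamma}$ in $\Lambda$, with centers at mutual distance at least $e^{-n+2g}$. Define $A_i$, $\ell_i$ and $q_i$ as in Section \ref{sec:compare}.

By \eqref{mgf} with $\theta=1/(2\sqrt u)$, we have $\sqrt{\ell_i}\le2L-3n$ except with probability $e^{-3n}$. On that event $q_i\ge q_*:=e^{-2n/3}$. This follows from Proposition \ref{first} at $y=n/4$, from $\kappa>0$, and from monotonicity in the soup time.

Let $X_i$ be the indicator of $\{\bP_u(A_i\mid\FF_{x_i,n-g})<q_*/4\}$. By Lemma \ref{RK},
\[
\tfrac14q_*\bE_uX_i\ge\bE_u[X_i\mathbf 1_{A_i}]\ge\tfrac12q_*(\bE_uX_i-e^{-3n})-Ce^{-L^2},
\]
so $\bE_uX_i\le3e^{-3n}$. Erase the $(n-g)$-excursions around all the $x_i$ at once, and condition on what remains. The $A_i$ are then independent, with conditional probabilities $\bP_u(A_i\mid\FF_{x_i,n-g})$. Hence
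\[
\bP(u_\Lambda\le u)\le Ce^{-2n}+\exp(-e^{n/3}/4).
\]
By \eqref{mgf}, $T_u\ge u-n\sqrt u$ except with negligible probability. Lemma \ref{couple} now gives \eqref{lowertail}.

The difference between the $p$-th moments in Corollary \ref{moments} is $\int pz^{p-1}(F_\star-F_L)(z)\,dz$. By Theorem \ref{main}, the range $|z|\le10n$ contributes $O(L^{p\sigma-\theta})$. The rest is negligible. For $F_L$ this follows from \eqref{uppertail}, \eqref{lowertail} and $F_L(-2L)=0$. For $F_\star$ it holds because $Y_\star$ has exponential tails: use \eqref{Zfacts} on the left, and \eqref{weighted} and \eqref{uppertail} at $z=2\log L$ on the right.

Since $\sigma$ is arbitrary, the moments converge at the stated rate. The formulas for the mean and variance follow by expanding the square, using $\bE W_\star=\gamma_E$ and $\Var W_\star=\pi^2/6$. \qed

\end{document}
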